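\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\pol}{\kappa^{O(1)}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\hw}{\mathrm{h}}
\newcommand{\mean}[1]{\big\langle \log |#1| \big\rangle}

\newtheorem{Th}{Theorem}
\newtheorem{Lemme}{Lemma}
\newtheorem{Cor}{Corollary}

\title[$E$-functions at moving points]{Lower bounds for values of $E$-functions at several moving points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_1,\ldots,F_k$ be $E$-functions and let $P$ be a polynomial with algebraic coefficients. How small can a non-zero number $P(F_1(\al_1),\ldots,F_k(\al_k))$ be when the algebraic points $\al_1,\ldots,\al_k$ vary independently? For points of bounded degree and modulus, and of logarithmic height at most $h$, the classical methods give lower bounds of the shape $\exp(-\exp(Ch))$, even for sums of exponentials. We prove the effective bound $\exp(-\exp(Ch^{1-\delta}))$ with $\delta>0$, without any independence assumption on the functions or on the points. This yields new approximation measures for zeros of $E$-functions and for logarithms of their values, and a subexponential algorithm for finding the sign of such expressions.
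\end{abstract}

\maketitle

\section{Introduction}

In 1929, Siegel~\cite{Si} extended the Lindemann--Weierstrass theorem to a class of entire functions that contains $e^z$ and the Bessel function $J_0$. In this paper an {\em $E$-function} is a power series $\sum_{n\ge0}a_nz^n/n!$ with algebraic coefficients which satisfies a non-zero linear differential equation over $\overline\Q(z)$, and such that the conjugates of $a_n$ and a common denominator of $a_0,\ldots,a_n$ are bounded by $c^{n+1}$ for some $c$.

Fischler and Rivoal~\cite{FR1} showed that an irrational number $\xi$ has integer linear forms $u_n\xi-v_n$ with geometric behaviour, like those of Ap\'ery, exactly when it is not a Liouville number. Deciding which approximations exist for a given constant is therefore a question about lower bounds. For values of $E$-functions at {\em fixed} algebraic points, good lower bounds are known: see Lang~\cite{La}, Shidlovskii~\cite{Sh}, Fischler and Rivoal~\cite{FR2}, and Adamczewski and Faverjon~\cite{AF}. In particular these values are never Liouville numbers.

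Much less is known about numbers defined implicitly, such as the zeros of $J_0$ or $\log(1+e)$. Here one has to bound $|J_0(p/q)|$ or $|e^{p/q}-1-e|$ from below, so that the {\em point} moves. Let $h$ be its logarithmic height. Evaluating a Taylor polynomial of degree $T$ at this point costs a factor $e^{hT}$, while the factorials gain only $T^T$. Hence the classical constructions require $T\ge e^{h}$, and they give lower bounds no better than
\begin{equation}\label{eqold}
\exp(-\exp(Ch)).
\end{equation}
For explicit versions of these constructions, see Mahler~\cite{Ma} and Sert~\cite{Se} for sums of exponentials, and Brownawell~\cite{Br} for Siegel's method. The measure $|\xi-p/q|\ge\exp(-Cq^C)$ proved by Fischler and Rivoal~\cite{FR3}, for logarithms $\xi$ of values at rational points of $E$-functions with rational coefficients, has the shape~\eqref{eqold} too. Far better bounds are known for $|e^\al-\beta|$ with $\al$ and $\beta$ algebraic (see~\cite{NW}, and the recent papers~\cite{OA},~\cite{Ch2}), but their proofs rest on the addition law of the exponential. To our knowledge,~\eqref{eqold} has not been improved even for $e^{\al_1}+e^{\al_2}-1$.

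Our main result saves a power of $h$ in~\eqref{eqold}, for arbitrary $E$-functions and any number of points. We denote by $\hw(\al)$ the absolute logarithmic Weil height, and by $\hw(P)$ the height of the projective point whose coordinates are $1$ and the coefficients of $P$. All number fields are embedded in $\C$.

\begin{Th}\label{th1}
Let $F_1,\ldots,F_k$ be $E$-functions. There exist effective constants $\delta\in(0,1)$ and $C>0$ with the following property. Let $\LL$ be a number field, $\al_1,\ldots,\al_k\in\LL$ and $P\in\LL[X_1,\ldots,X_k]$. Let $h,B\ge1$ and $H\ge3$ be such that
$$\hw(\al_i)\le h,\qquad \hw(P)\le\log H,\qquad \max\big([\LL:\Q],\,\deg P,\,|\al_i|\big)\le B$$
for every $i$. Then $\Lambda=P(F_1(\al_1),\ldots,F_k(\al_k))$ either vanishes or satisfies
$$|\Lambda|\ge\exp\Big(-(\log H)^C\exp\big(C(h^{1-\delta}+B^C)\big)\Big).$$
\end{Th}

Nothing is assumed about relations between the functions $F_i(\al_iz)$, and these relations may change with the points. The interest of the theorem lies in the dependence on $h$: for fixed points, the results quoted above are better with respect to $H$.

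\begin{Cor}\label{cor1}
Let $\Phi\neq0$ be a linear combination of $E$-functions whose coefficients are values of $E$-functions at algebraic points, and let $\xi$ be a zero of $\Phi$. There exist $\delta\in(0,1)$ and $C>0$ such that
$$|\xi-\beta|\ge\exp\Big(-\exp\big(C(\hw(\beta)^{1-\delta}+d^C)\big)\Big)$$
for every $d\ge 1$ and every algebraic number $\beta\ne\xi$ of degree $d$.
\end{Cor}

For instance, if $\xi$ is $\log(1+e)$, $\log J_0(1)$ or a zero of $J_0$, then
$$\Big|\xi-\frac pq\Big|\ge\exp\Big(-\exp\big(C(\log q)^{1-\delta}\big)\Big)$$
for all fractions $p/q\neq\xi$ with $q\ge2$. This falls short of what one expects, namely that these numbers are not Liouville numbers. We do not prove that here.

\bigskip

In the proof we replace $\al_i$ with $zx_i$, where $z,x_1,\ldots,x_k$ are variables. The auxiliary polynomial can then be constructed with a height that does not involve the factor $e^{hT}$, and $\Lambda$ being small forces a zero of high multiplicity at $(z,x)=(1,\al)$. A variant of Roth's lemma shows that this is possible only if the $\al_i$ satisfy an algebraic relation of very small size. We deal with such relations, and with those between the functions, by using the pigeonhole principle beforehand.

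Several ingredients have a history. Auxiliary polynomials in dual variables come from Chudnovsky's graded Pad\'e approximants~\cite{Ch1}, and our use of Wronskians follows Shidlovskii~\cite{Sh} and Roth~\cite{Ro}. The multiplicity lemma is a relative of Faltings' product theorem~\cite{Fa}. It uses the factorials at the finite places, in the spirit of B\'ezivin--Robba~\cite{BR} and Andr\'e~\cite{An}. A comparable saving of a power of the height of the point occurs in Bombieri's work on $G$-functions~\cite{Bo}.

We prove four lemmas in \S~\ref{seclem}, and Theorem~\ref{th1} in \S~\ref{secdem}. In \S~\ref{seccons} we deduce Corollary~\ref{cor1}, a result on approximations with prescribed growth and an algorithmic consequence, and we state some open questions.

\section{Preliminary lemmas}\label{seclem}

Throughout \S\S~\ref{seclem} and~\ref{secdem}, the constants implied by $\ll$ and $O$, and those denoted by $c$, depend only on $F_1,\ldots,F_k$. The same holds for the number of variables of the polynomials we consider.

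\subsection{Differential systems}

By Andr\'e's theorem (\cite{An}, Theorems 4.2 and 4.3), every $E$-function is annihilated by a differential operator whose only possible finite singularity is a regular singularity at $0$. When this operator is made monic in $\theta=z\frac{d}{dz}$, its coefficients are polynomials. Hence $F_i$ is the first entry of a column $f^{(i)}$ of $E$-functions such that
\begin{equation}\label{eqsys}
\theta f^{(i)}=A_i(z)f^{(i)},
\end{equation}
where $A_i$ is a matrix of polynomials. Let $\K$ be a number field containing the coefficients of all the $A_i$ and $f^{(i)}$. For $x=(x_1,\ldots,x_k)$, we write $f(zx)$ for the column obtained by stacking $f^{(1)}(zx_1),\ldots,f^{(k)}(zx_k)$, and $n$ for its length.

\subsection{Sizes}

For a finite family $\mathcal U$ of polynomials with algebraic coefficients, let $\hw(\mathcal U)$ be the height of the projective point formed by $1$ and all their coefficients. The {\em size} $s(\mathcal U)$ is the sum of $\hw(\mathcal U)$ and the largest total degree. We use freely the standard estimates of~\cite{BG}, Chapter~1. In particular, a family of polynomial expressions in the members of $\mathcal U$, with integer coefficients, degree at most $r$ and length at most $L$, has size $\ll r\,s(\mathcal U)+\log L$. Liouville's inequality reads $\big|\log|\gamma|\big|\le[\LL:\Q]\,\hw(\gamma)$ for $\gamma\in\LL^*$.

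Given an integer $T\ge2$, we put
$$\lambda=\prod_{p\le T}p^{1/(p-1)}\qquad\mbox{and}\qquad \omega(i)=\prod_{p\le T}p^{\lfloor i/(p-1)\rfloor},$$
where $p$ runs through the primes. Mertens' theorem gives $\log\lambda=\log T+O(1)$. For every $i\geq 0$, the number $\lambda^i/\omega(i)$ is an algebraic integer whose conjugates have modulus at most $\prod_{p\le T}p\le4^T$. For $i\le T$, Legendre's formula shows that $\lambda^i/i!$ is an algebraic integer, and its conjugates have modulus at most $e^\lambda$.

The {\em twisted size} $s_T(\mathcal U)$ is the size of the family obtained on replacing the variable $z$ with $\lambda z$. It differs from $s(\mathcal U)$ by at most $\deg_z(\mathcal U)\log\lambda$. If $f^{[T]}$ denotes the truncation of $f(zx)$ modulo $z^T$, then the definition of $E$-functions gives
\begin{equation}\label{eqtrunc}
s_T(f^{[T]})\ll T\qquad\mbox{and}\qquad s(f^{[T]})\ll T\log T.
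\end{equation}

Our first lemma serves to eliminate variables. In it, $w$ is a tuple of variables which may include $z$.

\begin{Lemme}\label{lemnorm}
For $1\le i\le q$, let $g_i\in\LL[w,Y_i]$ have degree $e_i\ge1$ in $Y_i$, with leading coefficient $b_i(w)$, and put $E=e_1\cdots e_q$. Let $W\in\LL[w,Y_1,\ldots,Y_q]$ have degree at most $r$ in $Y_1,\ldots,Y_q$, with $r\ge1$. Put
$$\cM(w,Z)=(b_1\cdots b_q)^{rE}\prod_{\eta}\big(Z-W(w,\eta)\big),$$
where each $\eta_i$ runs through the roots of $g_i(w,\cdot)$, counted with multiplicity. Then $\cM\in\LL[w,Z]$. With respect to any group of the variables $w$ we have $\deg\cM\le E(\deg W+r\sum_i\deg g_i)$. Moreover
$$s(\cM)\ll E\Big(1+s(W)+r\sum_i s(g_i)\Big),$$
and the same holds with $s_T$ in place of $s$.
\end{Lemme}

\begin{proof}
The product is symmetric in the roots of $g_i$, of degree at most $rE$ in each of them. So $\cM$ is a polynomial of degree $rE$ in the coefficients of each $g_i(w,\cdot)$, and of degree at most $E$ in those of $W(w,\cdot)$. This proves the first two assertions.

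At a place $v$, let $\|\cdot\|_v$ be the maximum of the absolute values of the coefficients if $v$ is finite, and their sum otherwise. For $(w,Z)$ on the unit torus, the inequalities of Gauss and Landau give $|b_i(w)|_v\prod_{\eta_i}\max(1,|\eta_i|_v)\le\|g_i\|_v$. Therefore
$$|\cM(w,Z)|_v\le\big(\epsilon_v\max(1,\|W\|_v)\big)^E\prod_i\|g_i\|_v^{rE},$$
where $\epsilon_v=1$ if $v$ is finite and $\epsilon_v=2$ otherwise. The coefficients of $\cM$ satisfy the same bound, and we sum the logarithms over $v$. Finally, the construction commutes with $z\mapsto\lambda z$.
\end{proof}

\subsection{A variant of Roth's lemma}

With respect to the twisted size, $z=1$ behaves like a point of height $\log T$. This is how the factorials enter the next lemma. No separation between the partial degrees is required.

\begin{Lemme}\label{lemroth}
Let $0\le m\le k$ and $\al'\in\LL^m$. Let $W\in\LL[z,x_1,\ldots,x_m]$ be non-zero, with multiplicity $\mu\ge1$ at $(1,\al')$. Assume that $s_T(W)\le\sigma\mu$, where $\sigma\ge d=[\LL:\Q]$. Then at least one of the following holds:
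\begin{enumerate}
\item[$(i)$] $\log T\ll\sigma^{2^m}$.
\item[$(ii)$] Some non-zero $Q\in\LL[x_1,\ldots,x_m]$ with $s(Q)\ll\sigma^{2^m}$ vanishes at $\al'$.
\end{enumerate}
\end{Lemme}

\begin{proof}
Let $\bar s(U)$ be the sum of the degree of $U$ and the projective height of the coefficients of $U(\lambda z,x)$. We have $\bar s(W)\le\sigma\mu$. By Gelfond's inequality (\cite{BG}, Theorem 1.6.13), the sum of $\bar s(Q)$ over the irreducible factors $Q$ of $W$ over $\LL$, with repetition, is $\ll\bar s(W)$. Since multiplicities add up, one of these factors has multiplicity $\nu\ge1$ at $(1,\al')$ and satisfies $\bar s(Q)\ll\sigma\nu$.

Suppose first that $\nu=1$. If $Q$ does not involve $z$, we divide it by one of its coefficients and obtain $(ii)$ with $s(Q)\ll\sigma$. Otherwise, note that $Q$ is irreducible and vanishes at a point where $z=1$, so it is not divisible by $z$. Thus it contains two monomials whose degrees in $z$ are $0$ and $j$, with $1\le j\ll\sigma$. Consequently $\hw(\gamma\lambda^j)\ll\sigma$ for some $\gamma\in\LL^*$. Let $p$ be a prime with $2dj<p\le T$, and let $v$ be a valuation of $\overline\Q$ with $v(p)=1$. Then $v(\lambda^j)=j/(p-1)\le1/(2d)$, whereas $v(\gamma)=0$ or $|v(\gamma)|\ge1/d$. Hence $|v(\gamma\lambda^j)|\ge1/p$. The product formula yields
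$$2\,\hw(\gamma\lambda^j)\ge\sum_{2dj<p\le T}\frac{\log p}{p}\ge\log T-\log(dj)-O(1),$$
so that $\log T\ll\sigma$.

Suppose now that $\nu\ge2$. Then $Q$ involves at least two variables. Let $X$ be one of them, $X_0$ the corresponding coordinate of $(1,\al')$, and $e=\deg_XQ$. The resultant $U={\rm Res}_X(Q,\partial Q/\partial X)$ is non-zero, and $\bar s(U)\ll e\,\bar s(Q)$. Write its Sylvester matrix in the basis $(X-X_0)^j$, $0\le j\le2e-2$. The entries of the column with index $j$ have multiplicity at least $\nu-1-j$. Hence the multiplicity $\mu'$ of $U$ at $(1,\al')$ is $\gg\nu\min(e,\nu)$. As $e\ll\sigma\nu$, this gives $\bar s(U)\ll\sigma^2\mu'$. We start again with $U$, which involves fewer variables than $W$. After at most $m$ such steps we reach the case $\nu=1$.
\end{proof}

\subsection{Wronskians}

Consider holomorphic vector fields on a connected open subset of $\C^q$ which span the tangent space at some point. A {\em word} of length $u$ is a composition of $u$ of them.

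\begin{Lemme}\label{lemwr}
Let $\bY$ be an invertible holomorphic $\rho\times\rho$ matrix, and $\mathbf p$ a holomorphic row such that the first entry $R$ of $\mathbf p\bY$ is non-zero. For a word $\cD$, define $\mathbf p_{\cD}$ by $\cD(\mathbf p\bY)=\mathbf p_{\cD}\bY$. After multiplying $\bY$ on the right by a constant invertible matrix, we have $\mathbf p\bY=(R_1,\ldots,R_r,0,\ldots,0)$ with $R_1=R$, and the following holds. There are words $\cD^{(1)},\ldots,\cD^{(r)}$ of length less than $\rho$ such that the matrix with rows $\mathbf p_{\cD^{(i)}}$ has a non-zero $r\times r$ minor, equal to the product of $\det(\cD^{(i)}R_j)$ and a minor of $\bY^{-1}$.
\end{Lemme}

\begin{proof}
Take for $R_1=R,R_2,\ldots,R_r$ a basis of the $\C$-span of the entries of $\mathbf p\bY$. The corresponding change of $\bY$ does not affect the rows $\mathbf p_\cD$. Let $V_u$ be the span, over the meromorphic functions, of the rows $\cD(R_1,\ldots,R_r)$ with $\cD$ of length at most $u$. These spaces increase strictly until they become stable under differentiation, so $V_{r-1}$ is stable. Its orthogonal is stable as well. If the orthogonal were non-zero, a vector of minimal support in it, with one entry equal to $1$, would be constant. This would contradict the independence of the $R_j$. So we can choose the words with $\det(\cD^{(i)}R_j)\ne0$. The matrix with rows $\mathbf p_{\cD^{(i)}}$ is the product of $(\cD^{(i)}R_j)$ and the first $r$ rows of $\bY^{-1}$, and the lemma follows.
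\end{proof}

We deduce a rough multiplicity estimate, uniform in $x$. Sharper estimates of this kind are due to Bertrand and Beukers~\cite{BB}.

\begin{Lemme}\label{lemzero}
Let $x\in\C^k$, and let $U\in\C[z,\phi_1,\ldots,\phi_n]$ have degree at most $L$ in $z$ and at most $E\ge1$ in $\phi$. If $U(z,f(zx))$ is not identically zero, then its order $u$ at $z=0$ satisfies $u\ll E^{2n}(L+1)$.
\end{Lemme}

\begin{proof}
The $\rho\le(E+1)^n$ monomials of degree at most $E$ in $f(zx)$ form a non-zero solution of a system $\theta Y=A(z)Y$. By~\eqref{eqsys}, $A$ is a polynomial matrix of degree $O(1)$, whose operator norm (for the maximum norm) is $O(E)$ near $0$. Complete this solution to a fundamental matrix $\bY$ on the right half-plane. By Gronwall's lemma, $z^{cE}\bY$ and $z^{cE}\bY^{-1}$ remain bounded as $z\to0^+$.

Apply Lemma~\ref{lemwr} with the vector field $\theta$ and the row $\mathbf p$ of coefficients of $U$. We obtain a non-zero minor, which is a polynomial of degree at most $\rho(L+c\rho)$. Since $\theta$ does not decrease the order at $0$, this minor has order at least $u-2c\rho E$ at $0$. Comparing the order with the degree concludes the proof.
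\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{secdem}

If $\al_i=0$, we replace $\al_i$ with $1$ and $F_i$ with the constant function $F_i(0)$. So we may assume that all the $\al_i$ are non-zero. Let $a\ge4$ be a large integer, depending only on $F_1,\ldots,F_k$, and put
$$\delta=a^{-k-2}.$$
{\em The implied constants below, including those in the exponents $O(1)$, do not depend on $a$.} This is what allows $a$ to be chosen large with respect to them. The notation $o(1)$ refers to $h\to\infty$ with $a$ fixed.

We are free to increase $h$. It is therefore enough to derive a contradiction from the following assumptions, when $h$ is sufficiently large:
\begin{equation}\label{eqhyp}
B\le h^\delta,\qquad \hw(P)\le\exp(h^{1-\delta}),\qquad 0<|\Lambda|\le\exp\big(-\exp(4^{n+1}h^{1-\delta})\big).
\end{equation}
We adjoin $\K$ to $\LL$, so that $d=[\LL:\Q]\ll h^\delta$.

\subsection{Relations between the points}\label{subsecpts}

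Call a subset $I$ of $\{1,\ldots,k\}$ {\em $\sigma$-free} if no non-zero polynomial over $\LL$ of size at most $\sigma$ vanishes at $(\al_i)_{i\in I}$. The empty set is $\sigma$-free. The largest cardinality of a $\sigma$-free set is a non-increasing function of $\sigma$ with values in $\{0,\ldots,k\}$. It thus takes the same value $m$ at two consecutive terms $\ka$, $\ka^a$ of the sequence $h^{\delta a^i}$, $0\le i\le k+1$. We have
\begin{equation}\label{eqkappa}
h^\delta\le\ka\qquad\mbox{and}\qquad\ka^a\le h^{1/4}.
\end{equation}
In particular $d\ll\ka$, $\deg P\le\ka$ and $|\al_i|\le\ka$. After renumbering, $\{1,\ldots,m\}$ is $\ka^a$-free. Put $x'=(x_1,\ldots,x_m)$ and $\al'=(\al_1,\ldots,\al_m)$.

Let $j>m$. Some non-zero $g_j\in\LL[x',x_j]$ of size at most $\ka$ vanishes at $(\al',\al_j)$. Its non-zero coefficients as a polynomial in $x_j$ do not vanish at $\al'$. Replacing $g_j$ with a divided derivative with respect to $x_j$, we may assume that $\al_j$ is a simple root of $g_j(\al',\cdot)$, with $\deg g_j\le\ka$ and $s(g_j)\ll\ka$.

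By Liouville's inequality, the numbers $|\al_i|$ and $|\frac{\partial g_j}{\partial x_j}(\al',\al_j)|$ are at least $\exp(-c\ka^2h)$. The derivatives of $g_j$ of order at most $2$ are bounded by $\exp(c\ka^2)$ when the variables have modulus at most $2\ka$. By Rouch\'e's theorem there is a radius $\varrho\le1/4$, with $\log(1/\varrho)\ll\ka^2h$, such that the equations $g_j=0$ define holomorphic functions $x_j(x')$ on the closed polydisc of radius $\varrho$ about $\al'$, with $x_j(\al')=\al_j$. We may also ensure that $|x_i-\al_i|\le|\al_i|/8$ on this polydisc, for all $i\le k$. Let
$$\Omega=\big\{(z,x'):\ |z-1|\le1/4,\ \ |x_i-\al_i|\le\varrho\mbox{ for } i\le m\big\}.$$
We denote by $\mathbf o=(1,\al')$ its centre, and by $\langle\cdot\rangle$ the mean value over $\Omega$ for Lebesgue measure.

Let $y^{(i)}$ be the row solution of the dual system
$$\theta y^{(i)}=-y^{(i)}A_i\qquad\mbox{with}\qquad y^{(i)}(\al_i)=(1,0,\ldots,0).$$
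It is holomorphic on the disc of radius $|\al_i|/2$ about $\al_i$, and bounded there by $\exp(\pol)$ in view of Gronwall's lemma. This disc contains $zx_i$ when $(z,x')\in\Omega$. The product $y^{(i)}f^{(i)}$ is constant, equal to $F_i(\al_i)$.

Let $Y=(Y_1,\ldots,Y_n)$ and $\phi=(\phi_1,\ldots,\phi_n)$ be variables, split into blocks $Y^{(i)}$ and $\phi^{(i)}$ in the same way as $f$. For $U\in\LL[z,x,Y,\phi]$, we denote by $\widetilde U$ the function on $\Omega$ obtained by substituting
$$x_j=x_j(x')\ \ (j>m),\qquad Y^{(i)}=y^{(i)}(zx_i),\qquad\phi^{(i)}=f^{(i)}(zx_i).$$
If $U$ does not involve $Y$, then $\widetilde U$ is entire in $z$. The number $\Lambda$ enters through the identity
\begin{equation}\label{eqPi}
\widetilde\Pi=\Lambda,\qquad\mbox{where}\quad\Pi=P\big(Y^{(1)}\phi^{(1)},\ldots,Y^{(k)}\phi^{(k)}\big).
\end{equation}

Put $\Gamma=zx_1\cdots x_k\prod_{j>m}\partial g_j/\partial x_j$, so that $\widetilde\Gamma(\mathbf o)\neq0$. The vector fields $\widetilde\Gamma\,\partial/\partial z$ and $\widetilde\Gamma\,\partial/\partial x_i$ ($i\le m$) on $\Omega$ lift to derivations $\cD_0,\ldots,\cD_m$ of $\LL[z,x,Y]$. The images of the $x_j$ with $j>m$ are given by implicit differentiation, and
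$$\cD_iY^{(j)}=-\Big(\frac{\cD_iz}{z}+\frac{\cD_ix_j}{x_j}\Big)Y^{(j)}A_j(zx_j).$$
These derivations do not increase the degree in $Y$. The images of the variables form a family of size $\ll\ka$, of degree $O(1)$ in $z$. Hence applying the $\cD_i$ to a family of polynomials of degree at most $L$ increases the degree by $O(\ka)$, the height by $O(\ka+\log(L+1))$, and the twisted size by $O(\ka+\log(L+1)+\log T)$.

\begin{Lemme}\label{lembranch}
Let $U\in\LL[z,x,Y]$ with $\widetilde U\ne0$, and let $u$ be the multiplicity of $\widetilde U$ at $\mathbf o$.
\begin{enumerate}
\item[$(i)$] If $u$ and $\deg U$ are at most $e^h$, then
$\mean{\widetilde U}\ge-c\ka\big(\hw(U)+(\deg U+\ka u)h\big).$
\item[$(ii)$] If $U\in\LL[z,x]$, there is a non-zero $U_0\in\LL[z,x']$ with multiplicity at least $u$ at $\mathbf o$, such that
$\deg U_0\ll\ka^{k+1}(1+\deg U)$ and $s_T(U_0)\ll\ka^{k+1}(1+s_T(U))$.
\end{enumerate}
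\end{Lemme}

\begin{proof}
$(i)$ Among the exponents of total degree $u$ in the Taylor expansion of $\widetilde U$ at $\mathbf o$, let $\beta$ be the least one for the lexicographic order. The corresponding coefficient is
$$\gamma=\frac{(\cD_0^{\beta_0}\cdots\cD_m^{\beta_m}U)^{\sim}(\mathbf o)}{\beta!\;\widetilde\Gamma(\mathbf o)^u}\in\LL^*,$$
so that $\hw(\gamma)\ll\hw(U)+(\deg U+\ka u)h$. Apply Jensen's inequality on the lines through $\mathbf o$, and then to the lowest homogeneous part one variable at a time. This gives $\mean{\widetilde U}\ge\log|\gamma|+u(\log\varrho-\frac12)$. Liouville's inequality concludes the proof.

$(ii)$ Apply Lemma~\ref{lemnorm} to $U$ and $g_{m+1},\ldots,g_k$, with $w=(z,x')$. Then $\cM(z,x',\widetilde U)=0$ on $\Omega$. Since $\widetilde U\neq0$, the non-zero coefficient $U_0$ of the lowest power of $Z$ occurring in $\cM$ is a holomorphic multiple of $\widetilde U$.
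\end{proof}

\subsection{Relations between the functions}\label{subsecfct}

Let $b=n+5k+9$. For $0\le j\le n+1$, put
$$M_j=\ka^{b^j}\qquad\mbox{and}\qquad T_j=\exp(4^jh^{1-\delta}).$$
Call a subset $J$ of $\{1,\ldots,n\}$ {\em independent at level $j$} if $\widetilde U\ne0$ for every non-zero $U\in\LL[z,x',(Y_i)_{i\in J}]$ with $\deg_YU\le M_j$ and $s(U)\le T_j$. The empty set is independent at every level. As before, there is $j\le n$ such that the largest cardinality $l$ of an independent set is the same at levels $j$ and $j+1$. We fix this $j$ and a set $J$ of cardinality $l$ which is independent at level $j+1$. We write $t$ for the $l$-tuple of variables $(Y_i)_{i\in J}$.

Our parameters are
$$T=\lceil T_j^2\rceil,\qquad N=\lfloor T/\ka^4\rfloor,\qquad M=\lfloor M_{j+1}\rfloor,\qquad\rho=(M+1)^n.$$
Then $\rho\le\pol$, and~\eqref{eqhyp} implies $|\Lambda|\le T^{-T}$. For $a$ large enough,~\eqref{eqkappa} gives
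\begin{equation}\label{eqpar}
\pol\le\ka^a=o(\log T),\qquad \log T\le h\le\ka\log T,\qquad h=T^{o(1)}.
\end{equation}

For each $i\notin J$, there is a non-zero $G_i\in\LL[z,x',t,Y_i]$ with $\widetilde G_i=0$, $\deg_YG_i\le M_j$ and $s(G_i)\le T_j$. Since $J$ is independent, $G_i$ involves $Y_i$, and its leading coefficient in $Y_i$ defines a non-zero function on $\Omega$. We apply Lemma~\ref{lemnorm} to these $G_i$ and to the polynomial $\Pi$ of~\eqref{eqPi}, with $w=(z,x',t,\phi)$. As $\Pi$ has degree $\ll\ka$ and size $\ll T_0$, we obtain a polynomial
$$\cM=\sum_{i,\beta}\cM_{i,\beta}(z,x',\phi)\,t^\beta Z^i$$
of degree $\ll M_j^{n+2}$ in $(t,\phi,Z)$ and of size at most $T^{1/2+o(1)}$, such that
\begin{equation}\label{eqM}
\sum_{i,\beta}\widetilde{\cM}_{i,\beta}\;\widetilde t^{\,\beta}\Lambda^i=0\qquad\mbox{on }\Omega.
\end{equation}
Delete from $\cM$ the terms for which $\widetilde\cM_{i,\beta}=0$. Something remains, because the coefficient of the highest power of $Z$ is a non-zero element of $\LL[z,x',t]$. Let $\cN\in\LL[z,x',t,\phi]$ be the coefficient of the lowest power of $Z$ that remains. Since $\Lambda\ne0$, we may divide~\eqref{eqM} by the corresponding power of $\Lambda$. We obtain
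\begin{equation}\label{eqN}
|\widetilde\cN|\le|\Lambda|\exp(T^{1/2+o(1)})\le e^TT^{-T}\qquad\mbox{on }\Omega.
\end{equation}

Fix a monomial order on $t$ that refines the total degree, and let $\Delta(z,x',\phi)\,t^{\tau}$ be the leading term of $\cN$. Then $|\tau|\ll M_j^{n+2}$ and $\widetilde\Delta\ne0$. We need to know that $\widetilde\Delta$ is not too small.

\begin{Lemme}\label{lempivot}
We have $\mean{\widetilde\Delta}\ge-T^{1/2+o(1)}$.
\end{Lemme}

\begin{proof}
Write $\Delta(z,x',f(zx))=\sum_{i\ge0}\Delta_i(x)z^i$ with $\Delta_i\in\LL[x]$, and let $\nu$ be the least index such that $\widetilde\Delta_\nu\ne0$. Lemma~\ref{lemzero}, applied at a point where $\widetilde\Delta_\nu$ does not vanish, gives $\nu\le T^{1/2+o(1)}$. By~\eqref{eqtrunc} with $\nu+2$ in place of $T$, we have $s(\Delta_\nu)\le T^{1/2+o(1)}$. Lemma~\ref{lembranch}$(ii)$ then bounds the multiplicity of $\widetilde\Delta_\nu$ at $\mathbf o$ by $T^{1/2+o(1)}$, and Lemma~\ref{lembranch}$(i)$ yields
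$$\mean{\widetilde\Delta_\nu}\ge-T^{1/2+o(1)}.$$

Now fix $x'$. For some $L$ with $0\le L\le T^{1/2+o(1)}$, independent of $x'$, the function $v(z)=\log|z^{-\nu}\widetilde\Delta(z,x')|-L$ is non-positive on $|z|\le2$, and it is subharmonic. Its mean over the disc $|z-1|\le1/4$ is at least $64$ times its mean over $|z|\le2$, hence at least $64v(0)$. As $\log|z|$ has mean zero on the smaller disc, the mean of $\log|\widetilde\Delta(\cdot,x')|$ there is at least $64\log|\widetilde\Delta_\nu(x')|-63L$. It remains to average over $x'$.
\end{proof}

\subsection{The auxiliary polynomial}

For $|\beta|\le M$, dividing $t^\beta$ by $\cN$ takes at most $\rho$ steps, each of which requires a multiplication by $\Delta$. This gives
$$\Delta^\rho t^\beta=\cN Q_\beta+S_\beta,\qquad Q_\beta,S_\beta\in\LL[z,x',t,\phi],$$
where $S_\beta$ has degree at most $M$ in $t$ and contains no monomial divisible by $t^\tau$. At most $|\tau|(M+1)^{l-1}$ monomials in $t$ can occur in the $S_\beta$ (none if $\tau=0$). The family of all $Q_\beta$ and $S_\beta$ has degree at most $\pol$ in $(t,\phi)$. Its size and its twisted size are at most $T^{1/2+o(1)}$.

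We look for integers $p_{i,\mu,\beta}$, not all zero, and put
$$\Psi=\sum_{i=0}^N\ \sum_{\mu\in\{0,\ldots,N\}^m}\ \sum_{|\beta|\le M}p_{i,\mu,\beta}\,\frac{z^i}{\omega(i)}\,x'^{\mu}\,t^\beta.$$
Let $Q$ and $S$ be the same sums with $Q_\beta$ and $S_\beta$ in place of $t^\beta$. Then
\begin{equation}\label{eqdiv}
\Delta^\rho\Psi=\cN Q+S.
\end{equation}
Write $S=\sum_\gamma S^{(\gamma)}(z,x',\phi)\,t^\gamma$. {\em We require each function $\widetilde S^{(\gamma)}$ to be divisible by $z^T$.}

For $\nu<T$, the coefficient of $z^\nu$ in $S^{(\gamma)}(z,x',f(zx))$ is a polynomial in $x$ of degree $O(T)$. Multiply it by powers, with exponents $O(T)$, of the leading coefficients of $g_{m+1},\ldots,g_k$, and divide by these polynomials. The remainder has degree $O(\ka T)$ in $x'$ and degree less than $\ka$ in each of the other variables. It is enough to make its $O(\ka^kT^m)$ coefficients vanish. So the number of linear equations over $\LL$ is
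$$\ll M_j^{n+2}M^{l-1}\ka^kT^{m+1},$$
whereas the number of unknowns is $\gg\ka^{-4(k+1)}M^lT^{m+1}$. Since $d\ll\ka\le M_j$ and $M\gg M_j^{n+5k+9}$, there are at least $2d$ times as many unknowns as equations.

Multiply the equations attached to $z^\nu$ by $\lambda^\nu$, which amounts to replacing $z$ with $\lambda z$. Their coefficients are then built from the numbers $\lambda^i/\omega(i)$, from the twisted polynomials $S_\beta$ and $f^{[T]}$, and from $O(T)$ division steps, each of which adds $O(\ka)$ to the height. By~\eqref{eqtrunc}, every equation has projective height at most $\pol T$.

We now use Siegel's lemma in the following form (\cite{BG}, Theorem 2.9.19): $E$ homogeneous linear equations over $\LL$, each of projective height at most $\eta$, in $U\ge\max(1,2dE)$ unknowns have a non-zero solution in $\Z^U$ with entries bounded by $Ue^{\eta}$. It provides $\Psi\ne0$ with $|p_{i,\mu,\beta}|\le\exp(\pol T)$. Therefore
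\begin{equation}\label{eqPsi}
\deg\Psi\ll N,\qquad s_T(\Psi)\le\pol T,\qquad\hw(\Psi)\le\pol T+N\log\lambda.
\end{equation}
In particular $s(\Psi)\le T_j^4=T_{j+1}$. Since also $\deg_t\Psi\le M_{j+1}$, the choice of $J$ ensures that
$$\widetilde\Psi\ne0.$$

\begin{Lemme}\label{lemmult}
The multiplicity of $\widetilde\Psi$ at $\mathbf o$ is at least $N$.
\end{Lemme}

\begin{proof}
For $|z|\le\lambda$, the entries of $f(zx)$ are bounded by $\exp(c\ka T)$, so that $|\widetilde S^{(\gamma)}|\le\exp(\pol T)$. By Schwarz's lemma, $|\widetilde S^{(\gamma)}|\le(2/\lambda)^T\exp(\pol T)$ on $\Omega$. On $\Omega$ we also have $|\widetilde Q|\le\exp(\pol T)$ and $|\widetilde t^{\,\gamma}|\le\exp(\pol)$. Thus~\eqref{eqN} and~\eqref{eqdiv} give
$$\log|\widetilde\Delta^\rho\,\widetilde\Psi|\le-T\log T+\pol T\qquad\mbox{on }\Omega.$$
Using Lemma~\ref{lempivot} and~\eqref{eqpar}, we deduce that
$$\mean{\widetilde\Psi}\le-\tfrac12T\log T.$$
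If the multiplicity were less than $N$, then Lemma~\ref{lembranch}$(i)$,~\eqref{eqPsi} and~\eqref{eqpar} would give
$$-\mean{\widetilde\Psi}\ll\pol T+\ka^2Nh\le\pol T+\ka^{-1}T\log T=o(T\log T),$$
which is a contradiction.
\end{proof}

\subsection{End of the proof}

To every solution $y=(y^{(1)},\ldots,y^{(k)})$ of the dual systems, with arbitrary initial values, attach the column of all monomials of degree at most $M$ in the $n$ entries of the $y^{(i)}(zx_i)$. This column has length at most $\rho$. It is the image of its value at $\mathbf o$ under an invertible holomorphic matrix which does not depend on $y$, and these values span the whole space as $y$ varies. So we can form an invertible holomorphic matrix $\bY$ on $\Omega$ out of such columns, the first of which comes from the solution fixed in \S~\ref{subsecpts}.

Apply Lemma~\ref{lemwr} to $\bY$, to the vector fields $\cD_0,\ldots,\cD_m$, and to the row $\mathbf p$ of coefficients of $\Psi$ as a polynomial in $Y$. Here $R=\widetilde\Psi$, and $\mathbf p_\cD$ is given by the coefficients of $\cD\Psi$, which belong to $\LL[z,x]$. By~\eqref{eqPsi}, the polynomials $\cD\Psi$ with $\cD$ of length less than $\rho$ form a family of twisted size at most $\pol T$. We obtain a minor $W\in\LL[z,x]$ such that
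$$\widetilde W\ne0\qquad\mbox{and}\qquad s_T(W)\le\pol T.$$
By Lemma~\ref{lemmult}, the first column of $(\cD^{(i)}R_j)$ vanishes at $\mathbf o$ with multiplicity at least $N-\rho\ge N/2$. Hence so does $\widetilde W$.

Lemma~\ref{lembranch}$(ii)$ now provides a non-zero $W_0\in\LL[z,x']$ with multiplicity $\mu\ge N/2$ at $(1,\al')$ and
$$s_T(W_0)\le\pol T\le\pol\mu.$$
We apply Lemma~\ref{lemroth} with $\sigma=\pol$. Its first alternative, $\log T\le\pol$, contradicts~\eqref{eqpar}. Its second alternative gives a non-zero polynomial over $\LL$ of size at most $\pol\le\ka^a$ that vanishes at $\al'$, although $\{1,\ldots,m\}$ is $\ka^a$-free. So~\eqref{eqhyp} is impossible for large $h$.

Every constant above can be computed from the systems~\eqref{eqsys} and the growth constants of the $f^{(i)}$. Theorem~\ref{th1} is proved. \qed

\section{Consequences and questions}\label{seccons}

\subsection{Zeros and logarithms}

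Let us prove Corollary~\ref{cor1}. Write $\Phi(z)=\sum_{i=1}^rG_i(\gamma_i)F_i(z)$, with $E$-functions $F_i$, $G_i$ and algebraic numbers $\gamma_i$. We may assume that $\beta$ lies in a fixed closed disc about $\xi$ in which $\Phi$ has no other zero. Then $0<|\Phi(\beta)|\le c|\xi-\beta|$, where $c$ depends only on $\Phi$ and $\xi$. Now apply Theorem~\ref{th1} with $P=\sum_{i=1}^rX_iX_{r+i}$ and the points $\beta,\ldots,\beta,\gamma_1,\ldots,\gamma_r$. \qed

\medskip

The choice $\Phi(z)=e^z-F(\gamma)$ covers every logarithm of every non-zero value $F(\gamma)$ of an $E$-function at an algebraic point.

\subsection{Approximations with prescribed growth}

The main theorem of~\cite{FR1} requires a finite irrationality exponent, which is not known for the numbers of Corollary~\ref{cor1}. Its conclusion nevertheless holds for them in the following range.

\begin{Cor}
Let $\xi$ be an irrational real number as in Corollary~\ref{cor1}, with the corresponding $\delta$. Let $Q_n\to+\infty$ and $\eps_n\to0$ be positive, with
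$$\eps_n\ge\exp\big(-(\log\log Q_n)^{1+\delta}\big)$$
for large $n$. Then there are integers $u_n$, $v_n$ such that $u_n\sim Q_n$ and $u_n\xi-v_n\sim\eps_n$.
\end{Cor}

\begin{proof}
Let $p/q$ be the first convergent of $\xi$ with $q\ge\eps_n^{-2}$. The preceding convergent has denominator less than $\eps_n^{-2}$ and lies within $1/q$ of $\xi$. By Corollary~\ref{cor1},
$$\log\log q=O\big((\log(1/\eps_n))^{1-\delta}\big)=o(\log\log Q_n),$$
so that $q=o(Q_n)$. Since $|\xi-p/q|<q^{-2}$, every real number is within $2/q$, modulo $1$, of one of the numbers $u\xi$ with $Q_n\le u<Q_n+q$. We choose $u_n$ in this range and $v_n\in\Z$ such that $|u_n\xi-v_n-\eps_n|\le2/q\le2\eps_n^2$.
\end{proof}

\subsection{Computing signs}

\begin{Cor}
Fix $E$-functions $F_1,\ldots,F_k\in\Q[[z]]$ and $B\ge1$. Let $\al_1,\ldots,\al_k\in\Q\cap[-B,B]$ and $P\in\Q[X_1,\ldots,X_k]$, of degree at most $B$, be written in binary with $h$ digits in total. One can decide whether $P(F_1(\al_1),\ldots,F_k(\al_k))$ is negative, zero or positive in $\exp(O(h^{1-\delta}))$ bit operations.
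\end{Cor}

\begin{proof}
It is enough to compute this number with an error less than one third of the lower bound of Theorem~\ref{th1}. For this, $L=\exp(O(h^{1-\delta}))$ terms of each Taylor series suffice. The coefficients satisfy linear recurrences with polynomial coefficients, so the truncated expression can be computed exactly in time polynomial in $L$ and $h$.
\end{proof}

This applies to a linear combination of a fixed number of exponentials of rational numbers. With $P=X_1-\beta$, it also bounds the working precision needed to round correctly the value of an $E$-function at a rational point.

\subsection{Questions}

Metric heuristics suggest that $|\Lambda|\ge e^{-Ch}$ whenever $\Lambda\neq0$, for fixed $P$ and $B$. This would imply that no number in Corollary~\ref{cor1} is a Liouville number. Our argument cannot reach it. Indeed, Lemma~\ref{lemmult} needs the degree $M$ to exceed a power of $h/\log T$, while Lemma~\ref{lemroth} needs $\log T$ to exceed a power of $M$.

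The value of $\delta$ given by the proof is very small, and we have not tried to optimize it. Can $\delta$ be taken independent of the functions and of $k$? Can $h^{1-\delta}$ be replaced with $h^\eps$ for every $\eps>0$?

\end{document}
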